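\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\W}{\mathcal{W}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Infinite periodic groups of type $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we construct an infinite periodic group that has a classifying
space with finite $n$-skeleton. The groups are residually finite and all their
elements have odd order. The case $n=2$ is the recently solved problem on
finitely presented infinite periodic groups; our construction is independent of
that solution.
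\end{abstract}

\maketitle

\section{Introduction}

A group is {\em periodic} if each of its elements has finite order. The first
infinite finitely generated periodic groups were found by Golod \cite{G64}.
Novikov and Adian \cite{NA68} gave examples of bounded exponent, and Aleshin
\cite{A72} and Grigorchuk \cite{G80} gave examples acting on rooted trees.
Whether such a group can be finitely presented remained unknown for decades.
The nearest approaches were the finitely presented torsion-by-cyclic groups of
Grigorchuk \cite{G98}, Ol'shanskii and Sapir \cite{OS02} and Ivanov \cite{I02},
and the weakly finitely presented groups of bounded exponent in \cite{I02}. The
problem was solved in 2026 by OpenAI \cite{OA26a}, where it is shown that the
Steinberg group of a suitable graded algebra is infinite, finitely presented and
periodic.

Recall that a group is of {\em type $F_n$} if it has a classifying space with
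finitely many cells in dimensions $\le n$. Type $F_1$ means finitely generated
and type $F_2$ means finitely presented. Thus the general Burnside problem and
its finitely presented version are the first two cases of one question: is there
an $n$ such that every periodic group of type $F_n$ is finite? We know of no
published infinite example for any $n\ge 3$. The higher embedding theorems of
\cite{BM26}, \cite{OA26b} do not provide one, since they do not preserve
periodicity. We answer the question for all $n$.

\begin{thm}
For every $n\ge 1$ there is an infinite periodic group $G$ of type $F_n$.
Moreover, $G$ is residually a finite solvable group of odd order, and it acts on
an $n$-connected simplicial complex with finite stabilizers and finitely many
orbits of simplices.
\end{thm}

The group has to depend on $n$ in our construction.

\begin{thm}
None of the groups constructed for Theorem 1 is of type $FP_\infty$. In
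particular, for infinitely many $k$ there is a periodic group of type $F_k$ that
is not of type $F_{k+1}$.
\end{thm}

We do not decide whether an infinite periodic group of type $F_\infty$ exists.

The group $G$ satisfies an equation $G=G^\Xi\rtimes R$ with $\Xi$ and $R$ finite,
and passing to components shortens words by a factor larger than the exponent of
$R$. This makes $G$ periodic. We also find a complex $Y$ of cosets of finite
subgroups for which the natural map $Y\to Y^\Xi$ is highly connected. By the same
shortening, iterates of this map send every sphere into a cone, and so $Y$ is
highly connected. Two difficulties have to be overcome. In an ordinary wreath
product every level contributes homology, and we remove it by twisting with two
coprime cyclic groups in turn. Also, all the finite subgroups used in $Y$ must
reappear as components of subgroups of the same kind. For this we index the
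generators by a directed graph with no short cycles in which every small set of
vertices is dominated.

Several ingredients come from earlier work. Periodicity by contraction goes back
to \cite{A72}, \cite{G80}, and the isolation of components by commutators in a
group isomorphic to its own wreath product to P.~Neumann \cite{N86}. The
vanishing of homology by weights follows Quillen \cite{Q72}. Coset complexes are
used as in Abels and Holz \cite{AH93}. The directed graphs are due to Anbalagan,
Huang, Lovett, Norin, Vetta and Wu \cite{AHL15} and rest on a theorem of Haight
\cite{H73}.

We point out one conflict with the literature. A finite extension of $G$ is a
contracting regular branch group in the sense of \cite{B03}. Hence Theorem 1 is
incompatible with the assertion in \cite[Theorem 1.1]{B03} that such groups are
never finitely presented. Nothing from that article is used below.

\section{Eight Lemmas}

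Fix $n\ge1$, put $e=2n+1$, and choose a prime $p>e^2$. The number
$\mu=1+p+\dots+p^{p-1}$ is odd and prime to $p(p-1)$, so $p$ has multiplicative
order $p$ modulo every prime divisor of $\mu$. Let $\tau=C_p\times C_\mu$ be a
product of cyclic groups of these orders. A {\em $\tau$-group} is a group with an
action of $\tau$ by automorphisms.

Let $\zeta$ have order $\mu$ in the field $\F$ with $p^p$ elements. Let $V_p$ be
the group of functions $C_p\to\F^e$. Here $C_p$ translates the argument and the
generator of $C_\mu$ multiplies the $j$th coordinate by $\zeta^j$. Let $V_\mu$ be
the group of functions $C_\mu\to(\Z/\mu)^e$, where $C_\mu$ translates the argument
and the generator of $C_p$ multiplies the $j$th coordinate by $p^j$. Put
$V=V_p\times V_\mu$ and define
$$
\chi:V\to\Z/p\times\Z/\mu=\tau,\qquad
\chi(v,w)=\Big(\Tr\sum_j v_j(1),\ \sum_j w_j(1)\Big).
$$
Distinct powers of $\zeta$, and distinct powers of $p$ modulo $\mu$, differ by
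units. Hence Vandermonde determinants show that, for distinct
$r_1,\dots,r_k\in\tau$ with $k\le e$,
\begin{equation}\label{indep}
v\mapsto(\chi(r_i^{-1}v))_{i}\quad\text{maps $V_p$ onto $C_p^k$ and $V_\mu$ onto
$C_\mu^k$.}
\end{equation}

For a $\tau$-group $H$ define the $\tau$-group $\W H=H^\tau\rtimes V$ by
$$
(v\cdot f)(r)=\chi(r^{-1}v)\cdot f(r),\qquad (r'\cdot f)(r)=f(r'^{-1}r)
\qquad(v\in V,\ r,r'\in\tau).
$$
We say that $v$ {\em twists} the $r$th factor by $\chi(r^{-1}v)$. The formula
$(\delta h)(r)=r^{-1}\cdot h$ defines a $\tau$-embedding $\delta:H\to\W H$.

Call a finite solvable $\tau$-group {\em clean} if it has a $\tau$-epimorphism
onto some $V^j$, $j\ge0$, which induces isomorphisms on $H_i(-;\F_\ell)$ for all
$i\le e$ and all primes $\ell$. Direct products of clean groups are clean.

\begin{lemma}
Let $H$ be clean.

{\rm(a)} $H_i(H\rtimes\tau;\Z)=H_i(\tau;\Z)$ for $i\le e$. In particular, the
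group of coinvariants $(H^{\rm ab})_\tau$ is zero.

{\rm(b)} Every $\tau$-group $H^\tau\rtimes(V\times V^j)$, in which $V$ acts as in
$\W H$, is clean. In particular, $\W H$ is clean.
\end{lemma}

{\em Proof.} Only primes $\ell$ dividing $p\mu$ need attention. Let $C$ be the
one of $C_p$, $C_\mu$ whose order is prime to $\ell$. We claim that $C$ has zero
coinvariants on $H_i(V^j;\F_\ell)$ for $0<i\le e$. The cohomology of $V^j$ is the
tensor product of an exterior and a symmetric algebra on the dual of
$V^j/\ell V^j$. So, up to inversion, an eigenvalue of the generator of $C$ in
degree $i$ is a product of between $1$ and $e$ of its eigenvalues on $V/\ell V$.
If $\ell\mid\mu$, this product is $p^a$ with $0<a\le e^2<p$, which is not $1$. If
$\ell=p$, it is $\zeta^a$, where $a$ is a nonempty sum of at most $e^2$ of the
numbers $1,p,\dots,p^{p-1}$. Then $0<a<p^p$ and the digit sum of $a$ in base $p$
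is less than $p$. A positive multiple of $\mu$ below $p^p$ has $p$ equal nonzero
digits, so $\zeta^a\ne1$.

Thus $C$ has zero coinvariants on $H_i(H;\F_\ell)$ for $0<i\le e$, and (a) follows
from the Lyndon--Hochschild--Serre spectral sequence. A K\"unneth summand of
$H_i(H^\tau;\F_\ell)$, $0<i\le e$, involves at most $e$ factors in positive
degree. By (\ref{indep}), the $\ell'$-part of $V$ twists these factors
independently by $C$, so it has zero coinvariants. The same spectral sequence
gives (b). \qed
\smallskip

\begin{lemma}
{\rm(a)} Let a group $Q$ act on each of the groups $M_1,\dots,M_s$, possibly only
up to inner automorphisms. Let $N$ be an invariant normal subgroup of
$\prod M_i$ with projections $N_i$, and suppose that the $Q$-modules
$\bar N_i=N_i/[M_i,N_i]$ are finitely generated. Suppose that any two distinct
indices can be named $i,j$ so that the subgroup of $Q$ acting trivially on
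$\bar N_j$ has zero coinvariants on $\bar N_i$. Then $N=\prod N_i$.

{\rm(b)} Let $H_1,\dots,H_s$ be finite solvable $\tau$-groups with
$(H_i^{\rm ab})_\tau=0$. Let $Q$ act by twisting the $H_i$, so that for $i\ne j$
the elements not twisting $H_j$ twist $H_i$ by all of $\tau$. Then every
$Q$-invariant subdirect product of the $H_i$ equals $\prod H_i$.

{\rm(c)} If $H$ is finite and solvable and $(H^{\rm ab})_\tau=0$, then $\W H$ is
generated by $V$ and $\delta H$, and is the normal closure of $V$.
\end{lemma}

{\em Proof.} (a) The group $N$ contains every $[M_i,N_i]$. If its image in
$\bigoplus\bar N_i$ were proper, it would vanish in some simple quotient of
$\bigoplus\bar N_i$. As $N$ projects onto each summand, at least two summands
would map onto this simple module. The last hypothesis excludes that.

(b) By (a), the subgroup maps onto $\prod H_i^{\rm ab}$. Now use Goursat's lemma
and induction on $s$, noting that a nontrivial common quotient of two solvable
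groups has a nontrivial abelian quotient.

(c) The first claim follows from (b) and (\ref{indep}). The quotient by the
normal closure of $V$ is solvable and has trivial abelianization. \qed
\smallskip

We now choose the remaining parameters. Put
$$
b=2^{e+2},\quad q=2eb,\quad E=(p\mu)^{q+2},\quad c=2E,\quad D=(q+1)cq+1 .
$$
By \cite[Section 4]{AHL15}, for all $k,l$ there is a finite directed graph in
which every directed cycle has length at least $k$ and every set of at most $l$
vertices is {\em dominated}, that is, some vertex has an arc to each of its
members. Take $k=q+1$ and $l=qD$. Call the vertices {\em slots} and denote their
set by $P_{-1}$. Every nonempty set of at most $q$ slots has a {\em source}, a
member dominated by no member.

Let $P_0,\dots,P_n$ be further disjoint sets of size $D$, and let $J$ be their
union. A {\em label} is a set $\alpha\subseteq P_{-1}\cup J$ all of whose parts
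$\alpha_i=\alpha\cap P_i$ have at most $q$ elements. We also write
$\alpha=(\beta,A)$, where $\beta=\alpha_{-1}$ and $A=\alpha\cap J$.

If $S$ is a sufficiently large power of $V$, there is a map $\lambda$ from $S$ to
the set of labels with the following property.
\begin{equation}\label{color}
\begin{gathered}
\text{For every label $\alpha$ and any $e$ pairs $(r_l,y_l)\in\tau\times S$,}\\
\text{some $t\in S$ satisfies $\lambda(y_l-r_l^{-1}t)=\alpha$ for all $l$.}
\end{gathered}
\end{equation}
Indeed, for given data there are at least $|S|/e^2$ elements $t$ whose sets
$\{y_l-r_l^{-1}t\}_l$ are pairwise disjoint. So a random $\lambda$ fails with
probability exponentially small in $|S|$, and the number of data is polynomial in
$|S|$. Fix such $S$ and $\lambda$, and a surjection $\upsilon:S\to P_{-1}$.

Let $X=S^{J\cup\{*\}}$, where $*$ is one more coordinate. Put $i'=i+1$ for
$-1\le i<n$, and $n'=n$. Each $x\in X$ determines a label
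$\alpha(x)=(K(x),A(x))$ by
$$
\alpha(x)_i=\bigcap_{j\in P_{i'}}\lambda(x_j)_i\qquad(-1\le i\le n).
$$
For a slot $u$, let $X_u$ consist of those $x$ for which $\upsilon(x_*)=u$ and $u$
dominates $\bigcup_{j\in P_0}\lambda(x_j)_{-1}$. The sets $X_u$ are disjoint. If
$x\in X_u$, then $u$ dominates $K(x)$, and so $u\notin K(x)$.

Let $A\subseteq J$ be a label and let $O$ be a coset of $S^{A\cup\{*\}}$ in $X$.
Define $\alpha(O)=(K(O),A(O))$ by the same intersections, taken over $j\notin A$
only. Let $U(O)$ be the set of slots dominating
$\bigcup_{j\in P_0\setminus A}\lambda(x_j)_{-1}$. This set is nonempty and
disjoint from $K(O)$. We have $\alpha(x)\subseteq\alpha(O)$ for $x\in O$, and $O$
meets $X_u$ only if $u\in U(O)$. Conversely, choosing $\lambda(x_j)=\alpha(O)$ for
all $j\in A$ shows the following.
\begin{equation}\label{best}
\begin{gathered}
\text{For every slot $u$ there is $x\in O$ with $\alpha(x)=\alpha(O)$ and
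$\upsilon(x_*)=u$,}\\ \text{such that $x\in X_u$ if $u\in U(O)$.}
\end{gathered}
\end{equation}

For a $\tau$-group $H$ put
$$
\Phi(H)=\W\big((\W^{q+1}H)^X\big)\rtimes S^{J\cup\{*\}} .
$$
Here $\tau$ acts on $(\W^{q+1}H)^X$ coordinatewise. An element
$t\in S^{J\cup\{*\}}$ commutes with the outer $V$ and acts by
$(t\cdot f)(r)(x)=f(r)(x-r^{-1}t)$. Then
$$
\Phi(H)=H^\Xi\rtimes R,\qquad \Xi=\tau\times X\times\tau^{q+1},\qquad R=\Phi(1).
$$
The finite solvable group $R$ has exponent dividing $E$, and it permutes and
twists the factors of $H^\Xi$. For $A\subseteq J$ let
$$
R_A=\W\big((\W^{q+1}1)^X\big)\rtimes S^{A\cup\{*\}}\le R .
$$
This group is clean by Lemma 1. The group $R_A\rtimes\tau$ is transitive on
$\tau\times O\times\tau^{q+1}$ for each coset $O$ as above. The innermost copies
of $V$ in $R_\emptyset$ preserve all factors of $H^\Xi$ and, by (\ref{indep}),
twist them as required in Lemma 2(b).

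Let $\GG=\varprojlim\Phi^k(1)$, so that $\GG=\Phi(\GG)$ and $R\le\GG$. For
$0\le i\le q$, the group $V$ {\em at level $i$} is the subgroup $\delta^i(V)$ of
$\W^{q+1}\GG$, where $V$ is the top group of $\W^{q+1-i}\GG$.

We can now define the generators. Let $x\in X_u$, and list $K(x)$ as
$z_1,\dots,z_s$. Consider the following pairs, each formed by a subgroup
$B\le\W^{q+1}\GG$ and a set $\sigma$ of slots:
$$
(\delta^{q+1}R_{A(x)},\{u\}),\qquad (V\text{ at level }0,\{u\}),\qquad
(V\text{ at level }i,\{u,z_i\}),\quad 1\le i\le s .
$$
For each pair define a $\tau$-embedding $\theta:B\to\GG$ by the recursion
$$
\theta(y)=\delta\big((y_{x'})_{x'\in X}\big),\qquad
y_{x'}=\begin{cases} y&\text{if }x'=x,\\
\delta^{q+1}\theta(y)&\text{if }\sigma\subseteq K(x'),\\
1&\text{otherwise.}\end{cases}
$$
The first two cases are disjoint because $u\notin K(x)$, and the recursion
determines $\theta$ in each $\Phi^k(1)$ in turn. We call $\sigma$ the
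{\em support} of the generators $\theta(y)$.

For a set $\beta$ of at most $q$ slots, let $\Gamma(\beta)$ be generated by all
generators with support in $\beta$. For a label $\alpha=(\beta,A)$ put
$\Lambda_\alpha=\Lambda_A(\beta)=\la R_A,\Gamma(\beta)\ra$. Finally, let
$$
G=\la\,\Lambda_\alpha : \alpha\text{ is a label}\,\ra\le\GG .
$$

Every $g\in\Gamma(\beta)$ has the form $\delta((s_xg)_{x})$, where the maps
$s_x:\Gamma(\beta)\to\W^{q+1}\GG$ are $\tau$-homomorphisms. If $K\subseteq\beta$,
choose $x$ with $K(x)=K$ and $\upsilon(x_*)\notin\beta$. Then
$s_x=\delta^{q+1}\rho_K$, where $\rho_K:\Gamma(\beta)\to\Gamma(K)$ is a retraction
killing the generators whose support is not in $K$.

By a {\em system} we mean a family of $\tau$-groups $F(\beta)$, indexed by sets
of at most $q$ slots, with compatible $\tau$-embeddings $F(\beta')\to F(\beta)$
for $\beta'\subseteq\beta$. Examples are $\Gamma$, $\Lambda_A$ and
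$$
\Theta_O(\beta)=\begin{cases}
\Lambda_{A(O)}(\beta\cap K(O))&\text{if }\beta\cap U(O)\ne\emptyset,\\
\Gamma(\beta\cap K(O))&\text{otherwise.}\end{cases}
$$
If $F$ is a system, so is $\W F$. For a slot $z$ we define one more system by
$$
\Res_zF(\beta)=\begin{cases}F(\beta)&\text{if }z\notin\beta,\\
\W F(\beta)\times F(\beta\setminus z)&\text{if }z\in\beta,\end{cases}
$$
where $F(\beta)$ is embedded in $\Res_zF(\beta\cup z)$ by $(\delta,\mathrm{id})$.
The map $\delta$ in the first case and the first projection in the second give a
morphism of systems $\Res_zF\to\W F$. For $x\in X$ with
$K(x)=\{z_1,\dots,z_s\}$ put
$$
H_x=\Res_{z_1}\cdots\Res_{z_s}F_x,\qquad\text{where }
F_x(\beta)=\Lambda_{A(x)}(\beta\cap K(x)).
$$
On the subsets of a set $\beta\subseteq K(x)$, the morphisms just defined for the
slots of $\beta$ compose to a morphism $H_x\to\W^{|\beta|}\Lambda_{A(x)}$.

\begin{lemma}
The groups $\Gamma(\beta)$ and $\Lambda_A(\beta)$ are finite and clean, and have
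the following structure.

{\rm(a)} $\Lambda_A(\beta)=\big(\prod_{\xi\in\Xi}\Theta_{O(\xi)}(\beta)\big)
\rtimes R_A$, where $O(\xi)$ is the coset of $S^{A\cup\{*\}}$ containing the
$X$-coordinate of $\xi$.

{\rm(b)} Let $u\notin\beta$ be a source of $\beta\cup u$, where $|\beta|<q$. There
are isomorphisms, natural in $\beta'\subseteq\beta$,
$$
\Gamma(\beta'\cup u)\cong\Gamma(\beta')\times\prod_{x\in X_u}\W H_x(\beta').
$$
The first projection is $\rho_{\beta'}$. If $x\in X_u$ and
$\beta\subseteq K(x)$, the resulting map to
$\W^{|\beta|+1}\Lambda_{A(x)}(\beta')$ is $s_x$, with the unused levels suppressed
by means of $\delta$.
\end{lemma}

{\em Proof.} We use induction on the number of slots, treating $\Gamma$ before
$\Lambda_A$. Every group to which we apply Lemma 2 is finite and solvable by
induction. It is generated by images of clean groups, so its abelianization has
zero $\tau$-coinvariants.

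(b) Consider $\rho_{\beta'}$ together with the maps $s_x\rho_{K\cup u}$, where
$x\in X_u$ and $K\subseteq\beta'$. Suppose that all of them kill $g$. Then
$s_xg=1$ for $x\in X_u$. Let $x\notin X_u$. Since $u$ is a source, every generator
of $\Gamma(\beta'\cup u)$ whose support contains $u$ is attached to a point of
$X_u$. So if $u\notin K(x)$, then $s_x$ factors through $\rho_{\beta'}$ and
$s_xg=1$. If $u\in K(x)$, then $x\notin X_z$ for $z\in\beta'$, as no such $z$
dominates $u$. In this case $s_xg=\delta^{q+1}g'$, where $g'$ is a retract of $g$
and is again killed by all our maps. By induction on $k$, all such elements are
trivial in $\Phi^k(1)$. Thus the maps are jointly injective.

Fix $x\in X_u$. The map $s_x\rho_{K\cup u}$ depends only on $K\cap K(x)$. Consider
the image of $\Gamma(\beta'\cup u)$ in the product over all
$K\subseteq\beta'\cap K(x)$. One family of generators gives a diagonal copy of $V$
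at level $0$, and all other generators lie in $\delta(\W^q\GG)$ in every
component. By Lemma 2(c), the image has the form $\W H$ and is the normal closure
of this $V$. The same family is killed by $\rho_{\beta'}$ and by the maps for the
other points of $X_u$. Hence $\Gamma(\beta'\cup u)$ is the direct product of
$\Gamma(\beta')$ and of these images.

To identify $H$, repeat the argument one level down. If $z_1\notin\beta'$, then
level $1$ is unused. If $z_1\in\beta'$, divide the sets $K$ into those that
contain $z_1$ and those that do not. The copy of $V$ at level $1$ is trivial in
the second part. In the first part the image has the form $\W H'$ and is the
normal closure of that copy. So $H$ is the direct product of its images in the two
parts. Continuing with $z_2,\dots,z_s$, we arrive at single sets $K$, for which the
group generated is $\Lambda_{A(x)}(K)$. This is the definition of $H_x(\beta')$,
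and the identifications respect inclusions. Lemma 1 now shows that
$\Gamma(\beta'\cup u)$ is clean.

(a) Each generator is the product of an element of $R_\emptyset$ and an element of
$\GG^\Xi$. So $\Lambda_A(\beta)=N\rtimes R_A$, where $N\le\GG^\Xi$ is generated by
the $R_A$-conjugates of the latter elements. The projection of $N$ to the factor
$\xi$ is generated by the groups $\Gamma(\beta\cap K(x))$ for $x\in O(\xi)$ and
the groups $R_{A(x)}$ for $x\in O(\xi)\cap X_u$, $u\in\beta$. By (\ref{best}) it
equals $\Theta_{O(\xi)}(\beta)$. This group is either of the form
$\Gamma(\beta')$ or of the form $\Lambda_{A'}(\beta')$ with
$|\beta'|<|\beta|$, so it is clean. Lemma 2(b) shows that $N$ is the whole
product, and Lemma 1 shows that $\Lambda_A(\beta)$ is clean. \qed
\smallskip

Write an element of $\GG=\GG^\Xi\rtimes R$ as $g=(g_\xi)_\xi\,t$. Then
$(gg')_\xi$ is $g_\xi$ times a twist of $g'_{t^{-1}\xi}$. Let $\Omega$ be the union
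of the groups $\Lambda_\alpha$. It is a finite $\tau$-invariant generating set of
$G$.

\begin{lemma}
{\rm(a)} $G=G^\Xi\rtimes R$.

{\rm(b)} For every $x\in X$ there is a label $\bar\alpha(x)$ that contains
$\alpha(x')$ whenever $x'$ differs from $x$ in at most $cq$ coordinates of each
$P_i$. If $\xi$ has $X$-coordinate $x$ and $g\in\Omega^c$, then
$g_\xi\in\Lambda_{\bar\alpha(x)}$. Consequently, $g\in\Omega^l$ implies
$g_\xi\in\Omega^{\lceil l/c\rceil}$.
\end{lemma}

{\em Proof.} (a) Clearly $R\le G$, and Lemma 3(a) gives
$G\le G^\Xi\rtimes R$. Let $\alpha=(\beta,A)$ with $|\beta|\le2$; the corresponding
groups $\Lambda_\alpha$ generate $G$. Choose $u$ dominating $\beta$ and $x\in X_u$
with $\alpha(x)=\alpha$. By Lemma 3(a), $\Lambda_\emptyset(\beta\cup u)$ contains
$\Lambda_\alpha$ placed in any single factor over $x$. Conjugation by $R$ moves it
to all other factors.

(b) Let $\bar\alpha(x)_i$ consist of the elements that lie in $\lambda(x_j)_i$ for
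at least $D-cq$ indices $j\in P_{i'}$. Their number is at most
$qD/(D-cq)<q+1$, so $\bar\alpha(x)$ is a label with the first property. An element
of $\Omega$ changes at most $q$ coordinates of each $P_i$. Hence, by Lemma 3(a),
$g_\xi$ is a product of elements of groups $\Lambda_{\alpha(x')}$ with $x'$ as in
the statement. \qed
\smallskip

We turn to topology. Posets are identified with their order complexes. A map is
{\em $d$-connected} if it is bijective on $\pi_i$ for $i<d$ and surjective on
$\pi_d$, for all base points.

For a system $F$, let $C(F,\beta)$ be the poset of pairs $(\beta',gF(\beta'))$ with
$\beta'\subsetneq\beta$ and $g\in F(\beta)$, ordered by inclusion. It is nonempty
if $\beta\ne\emptyset$. If $F$ does not depend on some $z\in\beta$, then
$C(F,\beta)$ is contractible, as is seen by deleting $z$ from every $\beta'$. Call
$F$ {\em $(k,m)$-connected} if $C(F,\beta)$ is $k$-connected whenever
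$|\beta|\ge m$. Put $F^u(\beta)=F(\beta\cup u)$ for $u\notin\beta$ and $|\beta|<q$.

In the next two lemmas $M(F,\beta)$ stands for $\pi_kC(F,\beta)$. The group
$F(\beta)\rtimes\tau$ acts on it, up to inner automorphisms if $k=1$. By the
subgroup {\em generated} by a subset of $M(F,\beta)$ we mean the smallest
invariant normal subgroup containing it.

\begin{lemma}
Let $1\le k<e$, and let $F$ be $(k-1,m)$-connected.

{\rm(a)} The system $F^u$ is $(k-1,m)$-connected. For $|\beta|\ge m$, the group
$M(F,\beta\cup u)$ is the quotient of $M(F^u,\beta)$ by the subgroup generated by
the image of $M(F,\beta)$.

{\rm(b)} If $F=(\prod F_i)\rtimes Q$, where $Q$ does not depend on $\beta$, then
$M(F,\beta)=\prod M(F_i,\beta)$ for $|\beta|\ge2m$.

{\rm(c)} If $F$ has clean values and $|\beta|\ge m$, then $F(\beta)\rtimes\tau$ has
zero coinvariants on $H_kC(F,\beta)$.

{\rm(d)} Suppose that $F$ has clean values and that $\W F$ and $\Res_zF$ are also
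$(k-1,m)$-connected. If $z\in\beta$ and $|\beta|\ge2m+1$, then
$M(\Res_zF,\beta)\to M(\W F,\beta)$ is an isomorphism.
\end{lemma}

{\em Proof.} (a) Remove from $C(F,\beta\cup u)$ the vertices with $\beta'=\beta$.
Adding $u$ to each $\beta'$ deforms the rest onto $C(F^u,\beta)$. The removed
vertices are cone points over the translates of $C(F,\beta)$, which are
$(k-1)$-connected. Apply the theorems of van Kampen and Hurewicz.

(b) The group $Q$ does not affect the complexes. The complex of a partial product
is a retract of the complex of $F$, so partial products are $(k-1,m)$-connected,
and it suffices to treat two factors. In the poset
$C(F_1,\beta)\times C(F_2,\beta)$, the elements whose index sets satisfy
$\beta_1\cup\beta_2\ne\beta$ form a subposet that deforms onto $C(F,\beta)$. Add
the other elements in increasing order. Each is a cone point over a join
$C(F_1,\beta_1)*C(F_2,\beta_2)$, where both sets are nonempty and one has at least
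$m$ elements. Such a join is $k$-connected, so $\pi_k$ does not change.

(c) The Borel construction of $C(F,\beta)$ for $F(\beta)\rtimes\tau$ is the
homotopy colimit of the classifying spaces of the groups $F(\beta')\rtimes\tau$,
$\beta'\subsetneq\beta$. The index poset is contractible. So, by Lemma 1(a), the
map from the Borel construction to the classifying space of
$F(\beta)\rtimes\tau$ is a homology isomorphism in degrees $\le e$. Its relative
homology in degree $k+1$ is the group of coinvariants in question.

(d) Put $\beta'=\beta\setminus z$. By (a) and (b), $M(\Res_zF,\beta)$ is the
quotient of $M(F^z,\beta')^\tau\times M(F,\beta')$ by the subgroup $N$ generated by
the diagonal image of $M(F,\beta')$. Let $N_0$ be the subgroup of $M(F^z,\beta')$
generated by the image of $M(F,\beta')$. By (c), $F(\beta)\rtimes\tau$ has zero
coinvariants on $N_0/[M(F^z,\beta'),N_0]$. By (\ref{indep}), Lemma 2(a) applies
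with $Q=\Res_zF(\beta)$ and gives $N=N_0^\tau\times M(F,\beta')$. The quotient is
$M(F,\beta)^\tau=M(\W F,\beta)$. \qed
\smallskip

\begin{lemma}
The systems $\Gamma$ and $\Lambda_A$ are $(e-1,b)$-connected.
\end{lemma}

{\em Proof.} Consider the systems $\Gamma$, $\Lambda_A$, $\Theta_O$, $F_x$ and all
systems obtained from them by repeatedly applying $\W$ and the $\Res_z$. They have
clean values. We show by induction on $k<e$ that all of them are
$(k,m_k)$-connected, where $m_0=3$ and $m_k=2m_{k-1}+4$. This suffices, since
$m_{e-1}\le b$.

For $k=0$ it is enough that $F(\beta)$ be generated by the $F(\beta')$ with
$|\beta'|\le2$. This is clear for the initial systems and is preserved by $\W$. It
is also preserved by $\Res_z$. Indeed, by Lemma 2(c), the subgroup so generated
projects onto both $\W F(\beta)$ and $F(\beta\setminus z)$, and it contains
$V\times1$, which normally generates the first factor.

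Let $k\ge1$ and $m=m_{k-1}$. We make two preliminary observations. First, let
$\beta\subseteq K(x)$ and $|\beta|\ge2m+1$. By Lemma 5(b),(d), the natural map
\begin{equation}\label{peel}
M(\W H_x,\beta)\to M(\W^{|\beta|+1}\Lambda_{A(x)},\beta)
=\prod M(\Lambda_{A(x)},\beta)
\end{equation}
is an isomorphism, the product being over $\tau^{|\beta|+1}$. If
$\beta\not\subseteq K(x)$, then $\W H_x$ does not depend on some slot of $\beta$,
and $M(\W H_x,\beta)$ is trivial.

Second, let $|\beta|\ge m+2$. The system $\Theta_O$ does not depend on slots
outside $K(O)\cup U(O)$. If $u\in U(O)$, then $\Theta_O^u$ does not depend on the
other slots of $U(O)$. So, by Lemma 5(a), $M(\Theta_O,\beta)$ is trivial except
possibly in two cases.
\begin{enumerate}
\item[(i)] $\beta\subseteq K(O)$. Then $M(\Theta_O,\beta)=M(\Gamma,\beta)$.
\item[(ii)] $\beta=\beta'\cup u$ with $u\in U(O)$ and $\beta'\subseteq K(O)$. Then
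$M(\Theta_O,\beta)$ is the quotient of $M(\Lambda_{A(O)},\beta')$ by the subgroup
generated by the image of $M(\Gamma,\beta')$.
\end{enumerate}

{\em Step 1: if $|\beta|\ge2m+2$, the image of $M(\Gamma,\beta)$ generates
$M(\Lambda_A,\beta)$.} By Lemmas 3(a) and 5(b),
$M(\Lambda_A,\beta)=\prod_\xi M(\Theta_{O(\xi)},\beta)$. Let $N$ be the subgroup
generated by the image. We claim that $N$ projects onto every factor. By
transitivity, it suffices to find one such factor over each coset $O$ of type (i)
or (ii).

In case (i), take $x$ from (\ref{best}) with $\upsilon(x_*)\notin\beta$. Then
$s_x=\delta^{q+1}$ on $\Gamma(\beta)$, and $M(\Gamma,\beta)$ maps isomorphically
onto a factor over $x$. In case (ii), take $x\in X_u$ from (\ref{best}). The slot
$u$ dominates $\beta'$, so it is a source of $\beta$. By Lemma 3(b), the composite
of $M(\Gamma^u,\beta')\to M(\Gamma,\beta)$ with the map to a suitable factor over
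$x$ is
$$
M(\Gamma^u,\beta')\to M(\W H_x,\beta')\to M(\Lambda_{A(O)},\beta')\to
M(\Theta_O,\beta).
$$
The first arrow is the projection to a direct factor, the second is (\ref{peel})
followed by a projection, and the third is the quotient map in (ii). All three are
onto, which proves the claim.

Now apply Lemma 2(a), with $Q$ generated by $\prod_\xi\Theta_{O(\xi)}(\beta)$ and
the innermost copies of $V$. For $\xi\ne\xi'$, the subgroup of $Q$ acting trivially
on the factor $\xi'$ acts on the factor $\xi$ through all of
$\Theta_{O(\xi)}(\beta)\rtimes\tau$. So Lemma 5(c) supplies the hypothesis, and $N$
is the whole product.

{\em Step 2: $M(\Gamma,\beta)$ is trivial if $|\beta|\ge2m+3$.} Let $u$ be a source
of $\beta$ and put $\beta'=\beta\setminus u$. By Lemmas 3(b) and 5(b) and by
(\ref{peel}), $M(\Gamma^u,\beta')$ is the direct product of $M(\Gamma,\beta')$ and
of copies of groups $M(\Lambda_{A(x)},\beta')$. The map from $M(\Gamma,\beta')$ to
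the first factor is the identity. Its map to any other factor is a twist of the map
in Step 1. Hence the subgroup generated by its image projects onto every factor.
Lemma 2(a) applies as in Step 1 and shows that this subgroup is all of
$M(\Gamma^u,\beta')$. Now use Lemma 5(a).

By Steps 1 and 2, $M(\Lambda_A,\beta)$ is trivial for $|\beta|\ge2m+3$. Hence
$M(F_x,\beta)$ and, by (i) and (ii), $M(\Theta_O,\beta)$ are trivial for
$|\beta|\ge2m+4$. By Lemma 5(b),(d), this vanishing is preserved by $\W$ and
$\Res_z$, with the same bound. The induction is complete. \qed
\smallskip

A {\em diagram} is a functor $Z$ to spaces from a finite family of finite sets
that is closed under subsets, such that $\pi_0Z(\emptyset)\to\pi_0Z(\alpha)$ is
always onto. For a set $P$, we say that $Z$ is {\em $d$-good in $P$} if the map
$$
\hocolim_{\alpha'}Z(\alpha')\to Z(\alpha),\qquad
\alpha'\subsetneq\alpha,\quad\alpha'\setminus P=\alpha\setminus P,
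$$
is $d$-connected whenever $|\alpha\cap P|>b$.

\begin{lemma}
{\rm(a)} Up to equivalence, a diagram $Z$ consists of subcomplexes of a CW complex
$\bar Z\simeq\hocolim Z$ in the following way. Each cell has a set as its
{\em support}, and $Z(\alpha)$ is the union of the cells with support in
$\alpha$. Vertices have empty support. If $Z$ is $d$-good in $P$, the supports of
cells of dimension $\le d$ meet $P$ in at most $b$ elements.

{\rm(b)} Let $Z_\xi$ be finitely many diagrams, and let $a_\xi$ be order-preserving
maps from a finite poset $Q$ to their index families. For a cell
$\gamma=\prod\gamma_\xi$ of $\prod\bar Z_\xi$, let $Q_\gamma$ consist of those
$y\in Q$ for which $a_\xi(y)$ contains the support of $\gamma_\xi$ for all $\xi$.
If $Q_\gamma$ is $(d-1)$-connected whenever $\dim\gamma\le d$, then
$$
\hocolim_{y\in Q}\ \prod_\xi Z_\xi(a_\xi(y))\to\prod_\xi\bar Z_\xi
$$
is $d$-connected.

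{\rm(c)} If $Z\to Z'$ is $(d+1)$-connected at every $\alpha$ and $Z'$ is $d$-good in
$P$, then so is $Z$.
\end{lemma}

{\em Proof.} Homotopy colimits preserve $d$-connected maps. This gives (c) at once.

For (a), build $Z(\alpha)$ by attaching cells with support $\alpha$ to the homotopy
colimit $L$ over all proper subsets of $\alpha$. The map $L\to Z(\alpha)$ is onto
on $\pi_0$, so no vertices are needed if $\alpha\ne\emptyset$. Suppose that $Z$ is
$d$-good in $P$ and $|\alpha\cap P|>b$. Let $L_P$ be the homotopy colimit in the
definition of goodness. The map $L_P\to L$ is a cobase change of a homotopy colimit
of the corresponding maps for the proper subsets of $\alpha$ that contain
$\alpha\cap P$. So it is $d$-connected. As $L_P\to Z(\alpha)$ is $d$-connected too,
so is $L\to Z(\alpha)$, and only cells of dimension greater than $d$ are needed.

In (b), the homotopy colimit is the union of the pieces $\gamma\times Q_\gamma$ in
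$(\prod\bar Z_\xi)\times Q$, and the map is the projection. Apply induction on the
skeleta of $\prod\bar Z_\xi$. \qed
\smallskip

Let $Y$ be the poset of pairs $(\alpha,g\Lambda_\alpha)$, where $\alpha$ is a label
and $g\in G$, ordered by inclusion. Let $\alpha=(\beta,A)$ and $g=(g_\xi)t$. The
coset $tR_A$ corresponds to a coset $h$ of $S^A$ in $S^J$. We view $h$ as a vector
whose coordinates in $A$ are {\em free} and whose other coordinates $h_j\in S$ are
{\em fixed}. For $\xi=(r,x,\dots)\in\Xi$ put
$$
O(\xi,h)=x-r^{-1}h+S^{\{*\}},\qquad\alpha(\xi,h)=\alpha(O(\xi,h)).
$$
By Lemmas 3(a) and 4(a), there is a decomposition, natural in $\alpha$,
\begin{equation}\label{cosets}
G/\Lambda_\alpha=\bigsqcup_h\ \prod_\xi G/\Theta_{O(\xi,h)}(\beta).
\end{equation}
Since $\Theta_{O}(\beta)\le\Lambda_{\alpha(O)}$, we obtain a map of posets
$$
\ph:Y\to Y^\Xi,\qquad
\ph_\xi(\alpha,g\Lambda_\alpha)=\big(\alpha(\xi,h),\
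g_\xi\Lambda_{\alpha(\xi,h)}\big).
$$

\begin{lemma}
The map $\ph$ is $(n+1)$-connected.
\end{lemma}

{\em Proof.} Write $\alpha_{\ge i}$ for the union of the parts $\alpha_j$,
$j\ge i$. For $-1\le i\le n$, let $Y_i(\alpha_{\ge i})$ be the subposet of $Y$ in
which this part of the label is prescribed. Then $Y_{-1}(\alpha)=G/\Lambda_\alpha$,
each $Y_{i+1}$ is the homotopy colimit of $Y_i$ over $\alpha_i$, and $Y$ is the
homotopy colimit of $Y_n$. The part $\alpha(\xi,h)_i$ depends only on the
coordinates of $h$ in $P_{i'}$. So, for $0\le i\le n$, the formula for $\ph$
defines maps of diagrams
$$
\ph_i:Y_i(\alpha_{\ge i})\to T_i(\alpha_{\ge i})=
\bigsqcup_h\ \prod_\xi Y_{i-1}\big(\alpha(\xi,h)_{\ge i-1}\big),
$$
where $h$ runs over the cosets of $S^{\alpha_{\ge i}}$ in
$S^{P_i\cup\dots\cup P_n}$. We prove three statements by induction on $i$.
\begin{enumerate}
\item[(A)] $\ph_i$ is $(e-i)$-connected for $0\le i\le n$.
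\item[(B)] $Y_i$ is $(e-i-1)$-good in $P_i$ for $-1\le i<n$.
\item[(C)] $Y_i$ is $(i+1)$-good in every $P_j$, $j\ge i$, for $-1\le i<n$.
\end{enumerate}
For $i=-1$, statement (C) is trivial. Statement (B) is Lemma 6, because the fibres
of the map in the definition of goodness are the complexes $C(\Lambda_A,\beta)$.

{\em Proof of {\rm(A)} for $i=0$.} Fix $h$ and write $O_\xi=O(\xi,h)$. Define a
diagram $Z_\xi$ on the subsets of $K(O_\xi)\cup\{\bullet\}$ by
$$
Z_\xi(\beta')=G/\Gamma(\beta'),\qquad
Z_\xi(\beta'\cup\bullet)=G/\Lambda_{A(O_\xi)}(\beta').
$$
It is $e$-good in $P_{-1}$ by Lemma 6, and its homotopy colimit is
$G/\Lambda_{\alpha(\xi,h)}$. Let $Q$ be the poset of sets $\beta$ of at most $q$
slots. Let $a_\xi(\beta)$ be $\beta\cap K(O_\xi)$, with $\bullet$ added if $\beta$
meets $U(O_\xi)$. By (\ref{cosets}), the part of $\ph_0$ over $h$ is the map of
Lemma 7(b).

A cell $\gamma$ of dimension $\le e$ has at most $e$ factors with nonempty support.
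So $Q_\gamma$ consists of the sets $\beta$ that contain a given set $\beta_0$ of at
most $eb$ slots and meet each of at most $e$ given nonempty sets. It is covered by
the subposets $\{\beta\supseteq\beta_0\cup\beta_1\}$, where $\beta_1$ meets those
sets and $|\beta_1|\le e$. Every nonempty intersection of these subposets has a
least element. Any $e+1$ of them intersect, because $eb+e(e+1)\le q$. By the nerve
lemma, $Q_\gamma$ is $(e-1)$-connected, as required.

{\em Varying $h$.} In the remaining steps we vary the coordinates of $h$ in one set
$P_j$ and apply Lemma 7(b) to the product over $\xi$ in the definition of $T_i$.
The parts of $\alpha(\xi,h)$ that vary are the part $j-1$ and, if $j=n$, the part
$n$. We regard each factor as a diagram in these parts. Call a cell $\gamma$ of
dimension $\le e$ {\em small} if at most one of its factors has nonempty support,
or if each support has at most $b$ elements in each part. In both cases the union
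of the supports is a label.

The condition defining $Q_\gamma$ is a separate condition on each fixed coordinate
$h_l$, $l\in P_j$. Namely, for each of the at most $e$ indices $\xi=(r,x,\dots)$
concerned, $\lambda(x_l-r^{-1}h_l)$ must contain the support of $\gamma_\xi$. If
$\gamma$ is small, then by (\ref{color}) the set $\Pi_l$ of admissible values of
$h_l$ is nonempty. We need two posets $Q$.

First, let $Q$ consist of the proper subcosets, in the direction of $P_j$, of a
coset with more than $b$ free coordinates in $P_j$. The target is then the product
belonging to that coset. Here $Q_\gamma$ is the join of more than $b$ nonempty sets
$\Pi_l$, so it is $(e-1)$-connected.

Second, let $Q$ consist of all cosets in $S^{P_j}$ with at most $q$ free
coordinates. Without the bound $q$, the poset $Q_\gamma$ would have a greatest
element. The missing elements are cone points over joins of more than $q$ nonempty
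sets. So $Q_\gamma$ is again $(e-1)$-connected.

In both situations, therefore, the map of Lemma 7(b) is $d$-connected if $d\le e$
and all cells of dimension $\le d$ are small.

{\em The induction step.} Let $0\le i<n$. Suppose that (A) holds for $i$ and that
(B) and (C) hold for $i-1$. When $h$ varies in $P_i$, only the part $i-1$ varies,
and by (B) and Lemma 7(a) all cells of dimension $\le e-i$ are small. The first
choice of $Q$ shows that $T_i$ is $(e-i)$-good in $P_i$. By (A) and Lemma 7(c),
statement (B) holds for $i$. The second choice of $Q$ shows that
$\hocolim_{\alpha_i}T_i\to T_{i+1}$ is $(e-i)$-connected. The map $\ph_{i+1}$ is
the composite of $\hocolim_{\alpha_i}\ph_i$ with this map, so (A) holds for $i+1$.

Now let $h$ vary in any $P_j$ with $j\ge i$. A cell of dimension $\le i+1$ either
has at most one factor of positive dimension, or has all factors of dimension
$\le i$. By (C) for $i-1$, it is small. Hence $T_i$ is $(i+1)$-good in $P_j$. Since
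$e-i\ge i+2$, Lemma 7(c) gives (C) for $i$.

Finally, $\ph$ is the composite
$$
Y=\hocolim Y_n\to\hocolim T_n\to Y^\Xi .
$$
The first arrow is $(n+1)$-connected by (A), as $e-n=n+1$. For the second arrow we
vary $h$ in $P_n$ and use the second choice of $Q$. By (C), $Y_{n-1}$ is $n$-good in
$P_{n-1}$ and in $P_n$. So, as in the last paragraph, all cells of dimension
$\le n+1$ are small, and this arrow is $(n+1)$-connected too. \qed

\section{Proofs of Theorems 1 and 2}

{\em Proof of Theorem 1.} The group $G$ is a subgroup of $\GG$, which is an inverse
limit of finite solvable groups of odd order. It is nontrivial and contains $G^\Xi$
by Lemma 4(a), so it is infinite.

We show by induction on $l$ that every $g\in\Omega^l$ has finite order. For $l=1$
this is Lemma 3. Let $l\ge2$. The exponent of $R$ divides $E$, so $g^E\in G^\Xi$. By
Lemma 4(b), each component of $g^E$ lies in $\Omega^{l'}$, where
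$l'=\lceil El/c\rceil=\lceil l/2\rceil<l$. These components have finite order, and
so does $g$. Thus $G$ is periodic.

The group $G$ acts on $Y$ with finite stabilizers and finitely many orbits of
simplices. The complex $Y$ is connected because the groups $\Lambda_\alpha$
generate $G$. Let $1\le k\le n$, and let $\Sigma$ be a simplicial map of a
$k$-sphere to $Y$. The cosets at the vertices of its image lie in $g_0\Omega^l$ for
some $g_0=((g_0)_\xi)t_0\in G$ and some $l$. We prove by induction on $l$ that
$\Sigma$ is null-homotopic. By Lemma 8, it suffices to show that every
$\ph_\xi\Sigma$ is null-homotopic.

Suppose that $l\le c$, and let $x$ be the $X$-coordinate of $t_0^{-1}\xi$. Let
$(\alpha,g\Lambda_\alpha)$ be a vertex of $\Sigma$. As $(g_\xi)t$ runs over
$g\Lambda_\alpha$, the $X$-coordinate of $t^{-1}\xi$ runs over $O(\xi,h)$. It
differs from $x$ in at most $cq$ coordinates of each $P_i$. By Lemma 4(b) and
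(\ref{best}),
$$
\alpha(\xi,h)\subseteq\bar\alpha(x),\qquad
g_\xi\in(g_0)_\xi\Lambda_{\bar\alpha(x)} .
$$
Hence all vertices of $\ph_\xi\Sigma$ lie below the single vertex
$(\bar\alpha(x),(g_0)_\xi\Lambda_{\bar\alpha(x)})$ of $Y$, and $\ph_\xi\Sigma$ is
null-homotopic. If $l>c$, then by Lemma 4(b) the cosets at the vertices of
$\ph_\xi\Sigma$ lie in $(g_0)_\xi\Omega^{\lceil l/c\rceil+1}$. Since
$\lceil l/c\rceil+1<l$, the induction hypothesis applies.

So $Y$ is $n$-connected. A group that acts on an $(n-1)$-connected complex with
finite stabilizers and finitely many orbits of cells is of type $F_n$
\cite{B87}. This proves Theorem 1. \qed
\smallskip

{\em Proof of Theorem 2.} Put $\hat G=G\rtimes\tau$. The group $R\rtimes\tau$
permutes and twists the factors of $G^\Xi$, so there is a homomorphism
$\hat G\to\hat G\wr\Sym(\Xi)$. By iteration, $\hat G$ acts on each $\Xi^k$, and the
stabilizer of a point $w\in\Xi^k$ has a component homomorphism $\psi_w$ to
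$\hat G$.

Choose $g\in R$ of order $p$. The cohomology of a subgroup of a finite group is a
finitely generated module over the cohomology of the group \cite{E61}. Hence, for
some $d>0$, there is a class in $H^d(R\rtimes\tau;\F_p)$ that restricts
nontrivially to $\la g\ra$. Let $\eta$ be its inflation to $\hat G$. Let
$\eta_k\in H^d(\hat G;\F_p)$ be the sum of the transfers of the classes
$\psi_w^*\eta$, where $w$ runs over representatives of the orbits on $\Xi^k$. Let
$g_j\in G^{\Xi^j}\le G$ have one component equal to $g$ and all other components
trivial.

Let $j\ge k$. Then $g_j$ fixes $\Xi^k$ pointwise. By the double coset formula, the
restriction of $\eta_k$ to $\la g_j\ra$ is the sum over all $w\in\Xi^k$ of the
restrictions of $\psi_w^*\eta$. Only one of the elements $\psi_w(g_j)$ is
nontrivial. It equals $g$ if $j=k$, and it has trivial image in $R\rtimes\tau$ if
$j>k$. So $\eta_k$ is nonzero on $\la g_k\ra$ and zero on $\la g_j\ra$ for $j>k$.
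The classes $\eta_k$ are therefore linearly independent, and $H^d(\hat G;\F_p)$ is
infinite dimensional. Thus neither $\hat G$ nor its finite index subgroup $G$ is of
type $FP_d$.

In particular, there is a largest $k$ for which $G$ is of type $F_k$, and $k\ge n$
by Theorem 1. As $n$ is arbitrary, Theorem 2 follows. \qed

\end{document}
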